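\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\renewcommand{\O}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\ad}{{\rm ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Frobenius kernels, reduction modulo $p$ and a short proof of\\ the De Concini--Kac--Procesi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection*{Degeneration philosophy for dimensions of simple modules}

This paper rests on a counting principle. If a finite group acts on a variety, then an equivariant coherent sheaf supported on one orbit has length divisible by the size of the orbit. The same holds for finite group schemes. In characteristic $p$, an orbit of the $a$-th Frobenius kernel of an algebraic group has length divisible by $p^{a\rho}$, where $\rho$ is the rank of the differential of the orbit map.

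To apply this to a simple module $V$ over an algebra $A$, one works with ${\rm End}\,V=A/{\rm Ann}\,V$. A two--sided ideal is stable under the adjoint action, and it stays stable when $A$ degenerates to a commutative algebra. The counting principle then gives a divisor of $(\dim V)^2$. Premet and Skryabin \cite{PS} introduced this idea for Lie algebras in prime characteristic.

\subsection*{A strategy for quantum groups at roots of unity}

Let $U_\e$ be a quantum group at a primitive $m$-th root of unity $\e$. We use an arithmetic degeneration and treat one prime at a time.

Write $m=p^an$ with $p\nmid n$. The R--matrix presents ${\rm End}\,V$ as a quotient of the quantized function algebra of the group $G$. Modulo $p$ the order of $\e$ drops to $n$, so the quantum Frobenius map of order $n$ turns the reduction of ${\rm End}\,V$ into a coherent sheaf on $G$, supported at one point. The divided powers of orders $n,2n,\ldots,(p^a-1)n$ exist in $U_\e$ because these orders are less than $m$. They make the sheaf invariant under an $a$-th Frobenius kernel, and the counting principle applies.

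\subsection*{The De Concini--Kac--Procesi conjecture and earlier work}

Let $G$ be a simply connected complex semisimple group. Assume that $m>1$ is odd, and prime to $3$ if $G$ has a factor of type $G_2$. Every simple module over the simply connected quantum group $U_\e$ factors through a finite--dimensional quotient $U_\eta$, and the character $\eta$ determines a conjugacy class $\O_\eta\subset G$. The following was proposed in \cite{DKP}.

\vskip 0.3cm
{\bf De Concini--Kac--Procesi conjecture.} {\em The number $m^{\frac12\dim\O_\eta}$ divides the dimension of every finite--dimensional $U_\eta$--module.}
\vskip 0.3cm

Its model is the Kac--Weisfeiler conjecture, proved by Premet \cite{Pr}. Special cases were settled in \cite{DKP2} (regular classes), \cite{Ca} (type $A$ with $m$ prime) and \cite{CCC} (spherical classes). Kremnizer \cite{Kr} outlined a proof for unipotent classes using quantum $\mathcal D$--modules.

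Sevostyanov \cite{S} proved the conjecture for all classes, provided that $m$ is prime to an integer $d'$ determined by $\O_\eta$. His proof goes through special normal orderings of roots, q-W--algebras, Zhelobenko type operators and a Skryabin equivalence. We neither use nor reprove those results.

Theorem \ref{main} below proves the conjecture in every case covered by \cite{S}, and in others. It needs no further condition on $m$ in types $A$, $B$, $C$, $D$ and $G_2$. For comparison, the condition of \cite{S} already excludes $3\mid m$ for the subregular unipotent class of ${\rm SL}_4$. In the remaining types a condition appears only at the prime $3$, and at $5$ for $E_8$, and it follows from the condition of \cite{S}.

\subsection*{The structure of the paper}

Section \ref{geom} contains the counting principle and the choice of an integral representative of a conjugacy class. Section \ref{qg} collects standard facts on quantum groups, and Section \ref{pf} proves the theorem. The Appendix is needed only when $m$ is divisible by a bad prime. It uses Lusztig's strata, in terms of which $d'$ is defined, and a known formula for the dimension of the classes in a stratum. Each section ends with bibliographic comments.

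\section{Conjugacy classes and their reduction modulo $p$}\label{geom}

No quantum groups appear in this section.

\subsection{Notation}

We regard $G$ as a split group over $\mathbb Z$, with Lie algebra $\g$, adjoint group $G_{\rm ad}$, maximal torus $H$, opposite Borel subgroups $B_\pm=HN_\pm$ and big cell $G^0=N_-HN_+$. Let $\Delta$ be the root system, $\alpha_i$ the simple roots, $\omega_i$ the fundamental weights, $x_\alpha(\cdot)$ the root subgroups, $Q\subset P$ the root and weight lattices, and $W$ the Weyl group. Short roots have square length $2$, and $d_i=(\alpha_i,\alpha_i)/2$. We write $\O_g$ for the conjugacy class of $g$ and $g=g_sg_u$ for the Jordan decomposition.

Throughout, $m>1$ is odd and prime to all $d_i$, and $p$ is a prime divisor of $m$. Such a prime is {\em bad} if $p=3$ and $G$ has a factor of type $F_4$, $E_6$, $E_7$ or $E_8$, or if $p=5$ and $G$ has a factor of type $E_8$. Otherwise it is {\em good}.

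We identify the field $\C$ with $\overline{\mathbb Q}_p$. Let $R$ be its ring of integers, $\m$ the maximal ideal of $R$, and $k=R/\m=\overline{\mathbb F}_p$.

For $y\in G(k)$ let $\rho(y)$ be the rank of the differential at $1$ of the map $G_{\rm ad}\to G$, $x\mapsto xyx^{-1}$. Clearly $\rho(y)\le\dim\O_y$.

\begin{lemma}\label{good}
If $p$ is good, then $\rho(y)=\dim\O_y$ for all $y\in G(k)$.
\end{lemma}

\begin{proof}
We may assume that $G$ is almost simple. In type $A$, centralizers in ${\rm GL}_N$ are smooth, being open subsets of vector spaces. In the other types $p$ is very good, so $G\to G_{\rm ad}$ is \'etale and orbit maps are separable by Richardson's theorem (see \cite{SS}, I.5).
\end{proof}

\subsection{Modules invariant under Frobenius kernels}

Let a finite group scheme $\Sigma$ over $k$ act on an affine variety $X$. Call a $k[X]$--module $M$ {\em $\Sigma$--invariant} if its inverse images on $\Sigma\times X$ under the action and under the projection are isomorphic. Equivalently, $k[\Sigma]\otimes M$ has a bijection which is semilinear with respect to the automorphism $(\gamma,x)\mapsto(\gamma,\gamma^{-1}x)$. No cocycle condition is required. The $a$-th Frobenius kernel of a group $\Gamma$ is denoted by $\Gamma_{(a)}$.

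\begin{lemma}\label{count}
Let a smooth affine algebraic group $\Gamma$ over $k$ act on $X$, and let $\Gamma^j\subset\Gamma$ be smooth closed subgroups whose Lie algebras generate ${\rm Lie}\,\Gamma$. Let $M$ be a finite--dimensional $k[X]$--module which is supported at a point $x$ and is $\Gamma^j_{(a)}$--invariant for all $j$. Then $p^{a\rho}$ divides $\dim M$, where $\rho$ is the rank of the map ${\rm Lie}\,\Gamma\to T_xX$.
\end{lemma}

\begin{proof}
First, a closed subgroup scheme $\Sigma\subset\Gamma_{(a)}$ containing all $\Gamma^j_{(a)}$ equals $\Gamma_{(a)}$. Indeed, suppose that $\Sigma\supset\Gamma_{(b-1)}$ with $1\le b\le a$. Up to a Frobenius twist, $\Gamma_{(b)}/\Gamma_{(b-1)}=\Gamma_{(1)}$, and the image of $\Sigma\cap\Gamma_{(b)}$ in this quotient contains all $\Gamma^j_{(1)}$. So the image has the full Lie algebra and equals $\Gamma_{(1)}$. Thus $\Sigma\supset\Gamma_{(b)}$.

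Let $\Sigma_x$ be the stabilizer of $x$ in $\Gamma_{(a)}$, and let $A=k[X]/I$ be the local algebra of functions on the orbit $\Gamma_{(a)}/\Sigma_x$. The algebra $k[\Sigma_x]$ is generated by $\dim\Gamma-\rho$ elements whose $p^a$-th powers vanish, so its dimension is at most $p^{a(\dim\Gamma-\rho)}$. Since $\dim A\cdot\dim k[\Sigma_x]=p^{a\dim\Gamma}$, the number $p^{a\rho}$ divides $\dim A$.

The ideal $I$ acts nilpotently on $M$, so it suffices to show that each $I^iM/I^{i+1}M$ is free over $A$. This module is again $\Gamma^j_{(a)}$--invariant, because the action and the projection are flat and pull $I$ back to the same ideal. Fitting ideals commute with base change, so its Fitting ideals in $A$ are stable under all $\Gamma^j_{(a)}$. By the first paragraph they are stable under $\Gamma_{(a)}$, and by transitivity each of them is $0$ or $A$. Over a local ring this implies freeness.
\end{proof}

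\subsection{Integral representatives of conjugacy classes}

\begin{lemma}\label{flat}
Let $L\supset H$ be a standard Levi subgroup, and let $\O$ be a conjugacy class of $L(\C)$ containing an element with semisimple part in $H(R)$. Then there is $g_0\in\O\cap L(R)$ whose reduction lies in $B_+(k)$ and has an $L$--conjugacy class of dimension $\dim\O$.
\end{lemma}

\begin{proof}
The class contains an element $hu$ with $h\in H(R)$ and $u\in N_+\cap L$. Conjugating by $H(\C)$ we make $u$ integral. Then $hu\in L(R_0)$, where $R_0$ is the ring of integers of a finite extension of $\mathbb Q_p$. The closure $Z$ of $\O$ in $L_{R_0}$ is flat over $R_0$, and its special fibre $Z_k$ is non--empty. Hence $\dim Z_k=\dim\O$.

The characteristic polynomial in a faithful representation is constant on $Z$, so the elements of $Z_k$ have finitely many classes of semisimple parts. A reductive group has finitely many unipotent classes \cite{L76}. Therefore $Z_k$ is a finite union of classes, and one of them has dimension $\dim\O$. Choose $y\in B_+(k)$ in this class.

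Every $k$--point of a flat $R_0$--scheme of finite type lifts to an $R$--point (see \cite{Liu}, \S10.1), so $y$ lifts to $g_0\in Z(R)$. The dimension of a class cannot increase under reduction. Thus $g_0$ lies in the closure of $\O$ and has a class of dimension at least $\dim\O$, which forces $g_0\in\O$.
\end{proof}

An arbitrary class need not have integral eigenvalues. We correct this by a translation.

\begin{proposition}\label{rep}
For every conjugacy class $\O\subset G(\C)$ there are a standard Levi subgroup $L$ and elements $g\in\O\cap L(\C)$, $t\in H(\C)$ with the following properties.

(i) $\alpha_i(t)=1$ if $\alpha_i$ is a root of $L$, and $\alpha_i(t)\in\m$ otherwise.

(ii) The element $g_0=gt^m$ lies in $L(R)\cap G^0(R)$. The elements $g$ and $g_0$ have the same unipotent part, and their semisimple parts have the same connected centralizer.

(iii) The reduction $y\in L(k)$ of $g_0$ has no non--zero fixed vector in $\g_k/{\rm Lie}\,L_k$, and $\dim\O_y=\dim\O$.
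\end{proposition}

\begin{proof}
Fix a compatible system of rational powers of $p$. Choose $g\in\O$ with $g_s\in H$, and write $g_s=p^{-\nu}h$, where $\nu$ is a rational cocharacter and $h\in H(R)$. Using $W$ we make $\nu$ dominant. Let $L$ be the Levi subgroup whose roots are orthogonal to $\nu$.

The roots $\alpha$ outside $L$ are non--trivial on the connected center of $L$. So there is an $R$--point $z$ of this torus with $\alpha(hz^m)\not\equiv1\pmod\m$ for all of them. Put $t=p^{\nu/m}z$. Then (i) holds and $t$ is central in $L$.

The roots outside $L$ also satisfy $\alpha(g_s)\neq1$. Hence $g_s$ and $g_st^m=hz^m$ have the same connected centralizer, which lies in $L$ and contains $g$. Conjugate $g$ in $L$ so that $g_0=gt^m$ is as in Lemma \ref{flat}. Since $y\in B_+(k)$ and $G^0$ is open, $g_0\in G^0(R)$. Finally, neither $g$ nor $y$ has eigenvalue $1$ on $\g/{\rm Lie}\,L$, so their connected centralizers lie in $L$. Their $L$--classes have equal dimensions, and hence so do their $G$--classes.
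\end{proof}

\subsection{Bibliographic comments}

Lemma \ref{count} is a version for higher Frobenius kernels of the freeness statements behind \cite{PS}. Tikaradze \cite{Ti} used a similar filtration for Poisson orders in prime characteristic. For the use of Fitting ideals compare Skryabin \cite{Sk}. The translation by $t$ replaces the reduction to exceptional elements of De Concini and Kac \cite{DK2}.

\section{Quantum groups at roots of unity}\label{qg}

The material of this section is known. We fix conventions and derive the formulas that will be used.

\subsection{The quantized enveloping and function algebras}

The simply connected quantum group has generators $E_i$, $F_i$ and $K_\lambda$, $\lambda\in P$. We put $K_i=K_{\alpha_i}$, $q_\beta=q^{(\beta,\beta)/2}$ and $q_i=q_{\alpha_i}$. As in \cite{CP}, the comultiplication is given on divided powers by
\begin{equation}\label{cop}
\begin{aligned}
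\Delta_q E_i^{(N)}&=\sum_{j=0}^N q_i^{j(N-j)}E_i^{(j)}\otimes E_i^{(N-j)}K_i^{j},\\
\Delta_q F_i^{(N)}&=\sum_{j=0}^N q_i^{j(N-j)}F_i^{(N-j)}K_i^{-j}\otimes F_i^{(j)}.
\end{aligned}
\end{equation}
We denote the antipode by $S$ and write $\Delta_qu=u_1\otimes u_2$.

Let $U_\e$ be the De Concini--Kac specialization at a primitive $m$-th root of unity $\e$ \cite{DK}. It contains $E_i^{(N)}$ and $F_i^{(N)}$ for $N<m$. The $m$-th powers of the $K_\lambda$ and of the root vectors $E_\beta$, $F_\beta$, $\beta>0$, generate a central subalgebra $Z_0$. For a character $\eta$ of $Z_0$, the algebra $U_\eta=U_\e/U_\e\,{\rm Ker}\,\eta$ has dimension $m^{\dim G}$.

Let $\dot U$ be Lusztig's modified form with divided powers over $\mathbb Z[q,q^{-1}]$, with weight idempotents $1_\lambda$. Let $\F$ be the quantized function algebra \cite{L09}. This is a Hopf algebra of linear forms on $\dot U$. It is free over $\mathbb Z[q,q^{-1}]$, stable under left and right translations by divided powers and by $K_i^{\pm1}$, and specializes to $\mathbb Z[G]$ at $q=1$. The adjoint action on it is
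$$
(\ad(u)f)(x)=f(S(u_1)xu_2).
$$
The algebra $\F$ is $Q$--graded, and $\ad(K_\lambda)$ acts in degree $\mu$ by $q^{(\lambda,\mu)}$. We write $\F_R\subset\F_\C$ and $\F_k$ for the specializations at $q=\e$.

\begin{proposition}{\bf (\cite{L90}, \S8; \cite{Lb}, Ch. 35; \cite{DL}, \S6)}\label{frob}
Let $n$ divide $m$, and let $\Lambda$ be a commutative $\mathbb Z[q,q^{-1}]$--algebra in which $q$ is a root of the $n$-th cyclotomic polynomial. There is a Hopf algebra homomorphism $\Lambda[G]\to\F_\Lambda$, $\varphi\mapsto\varphi^{[n]}$, with central image. It is dual to the quantum Frobenius homomorphism
$$
E_\beta^{(r)}1_\lambda\mapsto e_\beta^{(r/n)}1_{\lambda/n},\qquad F_\beta^{(r)}1_\lambda\mapsto f_\beta^{(r/n)}1_{\lambda/n}.
$$
Here $e_\beta$, $f_\beta$ are Chevalley root vectors, and the right hand sides are zero unless $n\mid r$ and $\lambda\in nP$.
\end{proposition}

If $m=p^an$ with $p\nmid n$, then $\e$ has order $n$ in $k$, and the proposition applies over $k$ to both $m$ and $n$. Let ${\rm Fr}$ be the Frobenius endomorphism of $G_k$. Comparing the dual maps on the generators of $\dot U$ gives
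\begin{equation}\label{two}
\varphi^{[m]}=(\varphi\circ{\rm Fr}^a)^{[n]}\quad\mbox{in }\F_k .
\end{equation}

\subsection{The Drinfeld map}

For a suitable convex order on the positive roots, the universal R--matrix is (\cite{CP}, Theorem 8.3.9)
$$
\R=\Theta\prod_{\beta>0}\sum_{r\ge0}q_\beta^{r(r-1)/2}(q_\beta-q_\beta^{-1})^rE_\beta^{(r)}\otimes F_\beta^r,\qquad \Theta=\sum_\lambda 1_\lambda\otimes K_\lambda .
$$
Put $\Phi(f)=(f\otimes{\rm id})(\R_{21}\R)$ for $f\in\F$, and
$$
X_\beta=(q_\beta-q_\beta^{-1})K_\beta^{-1}E_\beta,\qquad Y_\beta=(q_\beta-q_\beta^{-1})F_\beta .
$$
Move the two factors $\Theta$ in $\R_{21}\R$ together, using $\Theta(F_\beta\otimes E_\beta)\Theta^{-1}=F_\beta K_\beta\otimes K_\beta^{-1}E_\beta$. This gives a finite sum of ordered monomials
\begin{equation}\label{Phi}
\Phi(f)=\sum_{{\bf r},\lambda,{\bf r}'}q^{c({\bf r},\lambda,{\bf r}')}\,f\big(F^{({\bf r})}1_\lambda E^{({\bf r}')}\big)\,X^{\bf r}K_{2\lambda}Y^{{\bf r}'}.
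\end{equation}
The exponents $c({\bf r},\lambda,{\bf r}')$ are integers, and they are divisible by $m$ whenever ${\bf r}$, $\lambda$ and ${\bf r}'$ are.

In particular $\Phi$ specializes to a linear map $\Phi:\F_\C\to U_\e$. For $\varphi\in\C[G]$, formula (\ref{Phi}) and Proposition \ref{frob} show that $\Phi(\varphi^{[m]})\in Z_0$ and that $\eta(\Phi(\varphi^{[m]}))=\varphi(\pi(\eta))$, where
\begin{equation}\label{pi}
\pi(\eta)=\prod_{\beta>0}x_{-\beta}(\eta(X_\beta^m))\cdot h_\eta\cdot\prod_{\beta>0}x_\beta(\eta(Y_\beta^m)),\qquad \lambda(h_\eta)=\eta(K_{2\lambda}^m).
\end{equation}
This is the covering $\pi:{\rm Spec}\,Z_0\to G^0$ of \cite{DKP} in its R--matrix form (see \cite{DL}, \cite{BR}), and $\O_\eta$ is the class of $\pi(\eta)$. Other normalizations of $\pi$ differ by an automorphism or antiautomorphism of $G$, which affects none of the statements below.

\begin{proposition}{\bf (\cite{DKP}, \S6)}\label{conj}
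For every $g\in\O_\eta\cap G^0$ there is a character $\eta'$ with $\pi(\eta')=g$ and $U_{\eta'}\simeq U_\eta$.
\end{proposition}

\begin{lemma}\label{ideal}
Let $V$ be a simple $U_\eta$--module. Then the map $\F_\C\to{\rm End}\,V$ induced by $\Phi$ is surjective, and its kernel is a right ideal stable under $\ad(U_\e)$.
\end{lemma}

\begin{proof}
The elements $\ell(h)=(h\otimes{\rm id})\R$ and $\ell'(h)=(h\otimes{\rm id})\R_{21}$, $h\in\F_\C$, lie in $U_\e$. The element $\R_{21}\R$ commutes with all $\Delta_qu$, and $(\Delta_q\otimes{\rm id})(\R_{21}\R)=\R_{32}\R_{31}\R_{13}\R_{23}$. These two facts give
\begin{equation}\label{ids}
\Phi(\ad(u)f)=u_1\Phi(f)S(u_2),\qquad \Phi(fh)=\ell'(h_1)\Phi(f)\ell(h_2),
\end{equation}
which proves the statements about the kernel.

Since $\Delta_q\ell'(h)=\ell'(h_1)\otimes\ell'(h_2)$, identities (\ref{ids}) also give
$$
\Phi(f)\Phi(h)=\Phi\big((\ad(S^{-1}\ell'(h_1))f)\,h_2\big).
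$$
So the image of $\Phi$ in $U_\eta$ is a subalgebra stable under the adjoint action. By (\ref{Phi}), applied to highest weight matrix coefficients, it contains the $K_{2\omega_i}$. As $m$ is odd and each $K_\lambda^m$ is a non--zero scalar, it contains all $K_\lambda$. The adjoint actions of $E_i$ and $F_i$ take $K_{2\omega_i}$ to non--zero multiples of $E_iK_{2\omega_i}K_i^{-1}$ and $F_iK_{2\omega_i}$. Hence the image is all of $U_\eta$, and $U_\eta$ maps onto ${\rm End}\,V$.
\end{proof}

\subsection{Bibliographic comments}

The map $\Phi$ goes back to Drinfeld and to Reshetikhin and Semenov-Tian-Shansky. Recent accounts at roots of unity are \cite{BR} and \cite{LTV}. The passage from two--sided ideals to $\ad$--stable right ideals is familiar from the classification of bicovariant differential calculi \cite{BS}.

\section{The proof of the De Concini--Kac--Procesi conjecture}\label{pf}

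We now combine Lemma \ref{count}, Proposition \ref{rep} and Lemma \ref{ideal}. The Weyl group element $s$ in the theorem matters only for bad primes, and its definition is recalled in the Appendix.

\subsection{The divisibility theorem}

\begin{theorem}\label{main}
Let $m>1$ be odd and prime to all $d_i$, and let $\eta$ be a character of $Z_0$. For every bad prime $p$ dividing $m$, if there is one, assume that $Q/(1-s)P$ has no $p$--torsion, where $s\in W$ is attached to the Lusztig stratum of $\O_\eta$. Then $m^{\frac12\dim\O_\eta}$ divides the dimension of every finite--dimensional $U_\eta$--module.
\end{theorem}

By Lemma \ref{compare}, the assumption holds whenever $m$ is prime to the integer $d'$ of \cite{S}.

\begin{proof}
Let $V$ be a simple $U_\eta$--module and $p$ a prime divisor of $m$. Write $m=p^an$ with $p\nmid n$. It suffices to show that $p^{a\dim\O_\eta}$ divides $(\dim V)^2$.

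Take $L$, $g$, $t$, $g_0$ and $y$ from Proposition \ref{rep} for the class $\O_\eta$. By Proposition \ref{conj} we may assume that $\pi(\eta)=g$. Let $\tau$ be the automorphism of the algebra $\F_\C$ given by $(\tau f)(x)=f(xt)$, where $t$ stands for $\sum_\lambda\lambda(t)1_\lambda$. Let $\Psi:\F_\C\to{\rm End}\,V$ be induced by $\Phi\tau$. By Lemma \ref{ideal}, $\Psi$ is surjective, and $J={\rm Ker}\,\Psi$ is a right ideal stable under $\tau^{-1}\ad(U_\e)\tau$.

\vskip 0.2cm
{\em Step 1. A lattice in ${\rm End}\,V$.}
The operator $\Psi(f)$ is given by (\ref{Phi}) with $X_\beta$, $K_{2\lambda}$, $Y_\beta$ replaced by the operators
$$
X_\beta,\qquad \lambda(t)K_{2\lambda},\qquad \beta(t)^{-1}Y_\beta .
$$
By (\ref{pi}), their $m$-th powers on $V$ are the coordinates of $gt^m=g_0\in G^0(R)$, so they are scalars in $R$. Hence $\Psi(\F_R)$ lies in the $R$--span of finitely many monomials.

In a basis of $V$, all these operators and $\e$ are defined over one finite extension of $\mathbb Q_p$. Its ring of integers is Noetherian, so the same argument over that ring shows that $\Psi(\F_R)$ is itself finitely generated. It is torsion--free over a valuation ring and spans ${\rm End}\,V$, so it is free of rank $(\dim V)^2$. Let $\bar J$ be the image of $J\cap\F_R$ in $\F_k$, and put
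$$
M=\F_k/\bar J=k\otimes_R\Psi(\F_R).
$$
This is a right $\F_k$--module of dimension $(\dim V)^2$.

\vskip 0.2cm
{\em Step 2. The support of $M$.}
Regard $M$ as a $k[G]$--module through $\varphi\mapsto\varphi^{[n]}$. For $\varphi\in R[G]$ we have $\Psi(\varphi^{[m]})=\varphi(gt^m)=\varphi(g_0)$. So the central element $\varphi^{[m]}-\varphi(g_0)$ lies in $J\cap\F_R$ and annihilates $M$. By (\ref{two}), $M$ is supported at the unique point $x\in G(k)$ with ${\rm Fr}^a(x)=y$.

\vskip 0.2cm
{\em Step 3. A group acting on $G_k$.}
Let $L'$ and $H'$ be the images of $L$ and $H$ in $G_{\rm ad}$, and let $N^L_\pm$ be the unipotent radicals of the parabolic subgroups $LB_\pm$. The group
$$
\Gamma=L'\ltimes(N_-^L\times N_+^L)
$$
acts on $G_k$, with $L'$ acting by conjugation, $N^L_-$ by left translations and $N^L_+$ by right translations. If $L=G$, this is just the conjugation action of $G_{\rm ad}$.

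Since $p\nmid 2d_i$, the non--zero structure constants of ${\rm Lie}\,N_\pm$ are invertible in $k$. Thus ${\rm Lie}\,\Gamma$ is generated by the Lie algebras of $H'$ and of the root subgroups $x_{\pm\alpha_i}$ of $\Gamma$.

At the point $y$, the translations give a complement to $T_yL$ in $T_yG$. By Proposition \ref{rep} (iii), conjugations by $N_\pm^L$ give the same complement. So the map ${\rm Lie}\,\Gamma\to T_yG$ has rank $\rho(y)$. The rank at $x$ is the same, because the action is defined over $\mathbb F_p$ and an automorphism of $k$ takes $x$ to $y$.

\vskip 0.2cm
{\em Step 4. Invariance of $M$.}
We check that $M$ is invariant under the $a$-th Frobenius kernels of these generating subgroups.

The ideal $J$ is stable under all $\ad(K_\lambda)$, and $m$ is prime to the $d_i$. So $J$ and $M$ are graded by $Q/mQ$, and hence by $Q/p^aQ$. The map $\varphi\mapsto\varphi^{[n]}$ multiplies degrees by $n$, which is invertible modulo $p^a$. After rescaling degrees, $M$ is a $Q/p^aQ$--graded $k[G]$--module, that is, an $H'_{(a)}$--equivariant one.

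Now fix $i$ and put $c=\alpha_i(t)\in R$. For $N<m$ the ideal $J$ is stable under
$$
D_N^+=c^N\tau^{-1}\ad(E_i^{(N)})\tau,\qquad D_N^-=\tau^{-1}\ad(F_i^{(N)})\tau .
$$
By (\ref{cop}), for $v\in\dot U$,
\begin{equation}\label{D}
\begin{aligned}
(D_N^+f)(v)&=\sum_j c^jq_i^{j(N-j)}f\big(S(E_i^{(j)})\,v\,E_i^{(N-j)}K_i^j\big),\\
(D_N^-f)(v)&=\sum_j c^jq_i^{j(N-j)}f\big(S(F_i^{(N-j)}K_i^{-j})\,v\,F_i^{(j)}\big).
\end{aligned}
\end{equation}
These operators preserve $\F_R$, so they act on $M$. The image $\bar c\in k$ of $c$ is $1$ if $\alpha_i$ is a root of $L$, and $0$ otherwise.

In $k$ we have $q^n=1$, so translations by $K_i^n$ act trivially on $\F_k$. An element $\varphi^{[n]}$ is fixed by translations by $K_i$, and it is killed by translations by divided powers of order not divisible by $n$. Therefore, by (\ref{cop}), left and right translations by divided powers obey the ordinary Leibniz rule on products $\varphi^{[n]}f$. The factors $q_i^{j(N-j)}$ and $K_i^{\pm j}$ in (\ref{D}) depend only on $j$ and $N$ modulo $n$. We obtain
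\begin{equation}\label{leib}
D^\pm_{nr}(\varphi^{[n]}f)=\sum_{j=0}^r(\partial_j^\pm\varphi)^{[n]}\,D^\pm_{n(r-j)}f,\qquad 0\le r<p^a,
\end{equation}
where $\partial^\pm_j$ are the classical counterparts of (\ref{D}):
\begin{align*}
\sum_jz^j(\partial_j^+\varphi)(\,\cdot\,)&=\varphi\big(x_{\alpha_i}(-\bar cz)\,\cdot\,x_{\alpha_i}(z)\big),\\
\sum_jz^j(\partial_j^-\varphi)(\,\cdot\,)&=\varphi\big(x_{-\alpha_i}(-z)\,\cdot\,x_{-\alpha_i}(\bar cz)\big).
\end{align*}
The right hand sides are exactly the actions of $x_{\pm\alpha_i}(z)\in\Gamma$ on $k[G]$. Consider the operator $\sum_{r<p^a}z^rD^\pm_{nr}$ on $k[z]/(z^{p^a})\otimes M$. It is the identity modulo $z$, so it is bijective. By (\ref{leib}) it is semilinear with respect to $x_{\pm\alpha_i}(z)$. This is the required invariance.

\vskip 0.2cm
{\em Step 5. Conclusion.}
By Lemma \ref{count}, $p^{a\rho(y)}$ divides $\dim M=(\dim V)^2$. We have $\rho(y)=\dim\O_y=\dim\O_\eta$, by Lemma \ref{good} if $p$ is good and by Proposition \ref{bad} if $p$ is bad. The theorem follows.
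\end{proof}

\begin{corollary}
Under the assumptions of Theorem \ref{main}, put $b=m^{\frac12\dim\O_\eta}$. Then $U_\eta\simeq{\rm Mat}_b(A_\eta)$ for an algebra $A_\eta$ of dimension $m^{{\rm codim}\,\O_\eta}$.
\end{corollary}

\begin{proof}
The projective cover of a simple module $V$ occurs $\dim V$ times in the regular module. So $U_\eta\simeq\Pi^{\oplus b}$ for some projective module $\Pi$, and we take $A_\eta={\rm End}_{U_\eta}(\Pi)^{opp}$.
\end{proof}

\subsection{Bibliographic comments}

For $m$ prime to $d'$, the theorem and the corollary are due to Sevostyanov (\cite{S}, Ch. 6), who also identifies $A_\eta$ with a q-W--algebra. Reduction modulo $p$ was applied to this conjecture by Cantarini \cite{Ca}. The degeneration of $G_{\rm ad}$ to $\Gamma$ is the one familiar from the De Concini--Procesi compactification.

\section*{Appendix. Bad primes for exceptional groups}
\setcounter{section}{1}
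\renewcommand{\thesection}{\Alph{section}}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We recall three facts about conjugacy classes. In all of them the characteristic of the ground field is arbitrary.

\vskip 0.2cm
(a) (\cite{L15}, 2.1--2.4.) Let $\mathcal B$ be the flag variety, $\mathcal B_x$ the fixed point set of $x\in G$, and $e=\dim\mathcal B_x$. Then $\dim\O_x=2\dim\mathcal B-2e$. The image of the map ${\rm H}_{2e}(\mathcal B_x)\to{\rm H}_{2e}(\mathcal B)$ in $l$--adic homology is an irreducible $W$--module. Its isomorphism class, which we call the {\em label} of $x$, depends only on $Z_G(x_s)^\circ$ and $x_u$. A {\em stratum} is the set of elements with a given label.

\vskip 0.2cm
(b) (\cite{L15}, Theorem 5.2; \cite{L12}, Theorem 0.2.) Let $w$ have minimal length in its conjugacy class $\mathcal C\subset W$. The classes of least dimension meeting $B_+wB_+$ form a stratum, whose label depends only on $\mathcal C$. Every label arises in this way, and among the $\mathcal C$ giving it exactly one has the smallest fixed space in $\h={\rm Lie}\,H_\C$. The element $s$ {\em attached to the stratum} is any element of that class.

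\vskip 0.2cm
(c) (\cite{Du}, Theorem 1.2, the dimension statement, applied to a unipotent class with the given label; see \cite{L15}, 2.5.) For $\alpha\in\Delta$ let $\theta_\alpha$ be the least $\theta\in(0,2\pi]$ such that $\alpha$ is non--zero on the $e^{\sqrt{-1}\theta}$--eigenspace of $s$ in $\h$. Then the classes in the stratum have codimension
$$
\dim\h^s+\sum_{\alpha\in\Delta}\frac{\theta_\alpha}{2\pi}.
$$

We use these facts only in types $F_4$, $E_6$, $E_7$ and $E_8$, where (c) is a finite list of equalities between integers.

Let $C$ be the operator on $\h^*$ which is zero on the $s$--fixed vectors and equals $\frac{1+s}{1-s}$ on their orthogonal complement. The integer $d'$ of \cite{S} is a common denominator of the numbers $(C\alpha_i,\alpha_j)/d_j$. In other words, $d'C(Q)\subset P$.

\begin{lemma}\label{compare}
The torsion subgroup of $Q/(1-s)P$ is annihilated by $2d'$.
\end{lemma}

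\begin{proof}
If $\mu\in Q$ represents a torsion element, then $\mu$ is orthogonal to the $s$--fixed vectors. Hence $2d'\mu=(1-s)(d'C\mu+d'\mu)\in(1-s)P$.
\end{proof}

\begin{proposition}\label{bad}
Let $\O$ and $y$ be as in Proposition \ref{rep}, and let $s$ be attached to the stratum of $\O$. If $Q/(1-s)P$ has no $p$--torsion, then $\rho(y)=\dim\O$.
\end{proposition}

\begin{proof}
We work factor by factor. By Lemma \ref{good} we may assume that $G$ is almost simple of exceptional type.

\vskip 0.2cm
{\em Step 1. The label of $y$.}
By (a) and Proposition \ref{rep}, the elements $g$ and $g_0$ have the same label, and $\mathcal B_{g_0}$ and $\mathcal B_y$ have the same dimension $e$. An $e$--dimensional component of $\mathcal B_{g_0}$ specializes to a non--zero effective cycle in $\mathcal B_y$. So the $W$--equivariant specialization isomorphism ${\rm H}_{2e}(\mathcal B_\C)\simeq{\rm H}_{2e}(\mathcal B_k)$ takes a non--zero vector of the irreducible submodule attached to $g_0$ into the one attached to $y$. Thus $y$ has the same label as $\O$.

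\vskip 0.2cm
{\em Step 2. A system of positive roots.}
Let $\theta_1<\ldots<\theta_N\le\pi$ be the values of $\theta_\alpha$ other than $2\pi$. Put $\Delta_j=\{\alpha:\theta_\alpha=\theta_j\}$, and let $\Delta_0$ be the set of the remaining roots, which are those fixed by $s$. Choose $h_j\in\h$ with $sh_j=e^{-\sqrt{-1}\theta_j}h_j$ and $\alpha(h_j)\notin\mathbb R$ for all $\alpha\in\Delta_j$. The roots in $\Delta_0$ and in $\Delta_i$, $i>j$, vanish on $h_j$.

Define the {\em argument} of $\alpha\in\Delta_j$ to be that of $\alpha(h_j)$. Then $s$ increases it by $\theta_j$. Call $\alpha\in\Delta_j$ positive if its argument lies in $(0,\pi)$, and choose any positive system in $\Delta_0$. This is a lexicographic positive system in $\Delta$, and from now on $B_+$ and $N_+$ refer to it.

An $s$--orbit in $\Delta_j$ with $r$ elements makes $r\theta_j/2\pi$ turns around the origin, and it leaves the upper half plane once in each turn. So $s$ has length $l(s)=\sum_{j\ge1}|\Delta_j|\theta_j/2\pi$, and (c) becomes
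\begin{equation}\label{dimO}
\dim\O=|\Delta|-|\Delta_0|-l(s)+{\rm rank}(1-s\,|\,\h).
\end{equation}

By Step 1 and (b), $\O_y$ meets $B_+wB_+$ for all conjugates $w$ of $s$ of minimal length. One can pass from such a $w$ to $s$ by conjugations by simple reflections which do not decrease the length (\cite{GP}, Theorem 3.2.9). A class meeting one cell in such a chain also meets the next one \cite{EG}. So we may assume that $y=u\dot s$, where $u\in N_+$ and $\dot s$ is a representative of $s$.

\vskip 0.2cm
{\em Step 3. Absence of positive fixed vectors.}
Let $X$ be a rational $G_k$--module whose non--zero weights are roots. Let $X_+$ be the sum of the weight spaces of the positive roots outside $\Delta_0$. We claim that $y$ fixes no non--zero $v\in X_+$.

Suppose that $\dot sv=u^{-1}v$, and let $j$ be the largest index for which $v$ has a weight in $\Delta_j$. Let $G_j$ be the Levi subgroup with roots $\Delta_0\cup\bigcup_{i\ge j}\Delta_i$. The equation stays true if we discard the components of $v$ with weights outside $\Delta_j$ and replace $u$ by its projection to $G_j$. After this $y=u'w$, where $u'$ is a product of root elements for positive roots in $\Delta_j$, and $w\in G_{j+1}\dot s$ increases arguments by $\theta_j$. Note that the argument of a sum of two positive roots in $\Delta_j$ lies between their arguments, strictly if these differ.

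Let $\phi$ be the least argument occurring in $u'$. Write $u'=u_1u_2$, where $u_1$ involves only the argument $\phi$ and $u_2$ only larger ones. If $\phi+\theta_j<\pi$, replace $(y,v)$ by $(u_1^{-1}yu_1,u_1^{-1}v)$. This replaces $u'$ by $u_2\cdot wu_1w^{-1}$ and so increases $\phi$. After finitely many steps, all arguments occurring in $u'$ exceed $\pi-\theta_j$.

Now $wv=u'^{-1}v$ has only positive weights, so all arguments occurring in $v$ are less than $\pi-\theta_j$. Let $\psi$ be the least of them. Then $u'^{-1}v$ has the same non--zero component of argument $\psi$ as $v$, whereas $wv$ has no such component. This contradiction proves the claim.

\vskip 0.2cm
{\em Step 4. The rank of the orbit map.}
Let $\widetilde G=(G\times H)/Z(G)$ over $k$, where $Z(G)$ is the scheme--theoretic center. This group contains $G$ and is a central extension of $G_{\rm ad}$ by a torus. Put $X={\rm Lie}\,\widetilde G$, and let $\widetilde\h$ be its zero weight space. Then $\rho(y)=\dim X-\dim X^y$.

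Let $X_{\ge0}$ be the sum of $X_+$, $\widetilde\h$ and the root spaces of $\Delta_0$. It is stable under $N_+$. The operator $y-1$ induces a map
$$
X/X_{\ge0}\to X/(X_{\ge0}+yX_{\ge0}).
$$
A linear form on its cokernel is a $y$--fixed vector in $(X^*)_+$, so the map is surjective by Step 3. Its kernel therefore has dimension $\dim(X_{\ge0}+\dot sX_{\ge0})/X_{\ge0}=l(s)$. It follows that $X^y\cap(\widetilde\h+X_+)$ has codimension at most $l(s)+|\Delta_0|$ in $X^y$. By Step 3 again, taking the zero weight component embeds this intersection into $\widetilde\h^s$. Hence
\begin{equation}\label{bound}
\rho(y)\ge|\Delta|-|\Delta_0|-l(s)+{\rm rank}(1-s\,|\,\widetilde\h).
\end{equation}

The operator $1-s$ on $\widetilde\h$ factors as
$$
\widetilde\h\twoheadrightarrow{\rm Hom}(Q,k)\to{\rm Hom}(P,k)\hookrightarrow\widetilde\h,
$$
where the middle map is dual to $1-s^{-1}:P\to Q$. The cokernel of the latter is $Q/(1-s)P$, which has no $p$--torsion. So the rank in (\ref{bound}) is the same as in characteristic zero. Comparing (\ref{bound}) with (\ref{dimO}) gives $\rho(y)\ge\dim\O=\dim\O_y$, and the opposite inequality always holds.
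\end{proof}

\subsection*{Bibliographic comments}

Formula (c) was first observed by Sevostyanov \cite{S2} and was later proved by Duan \cite{Du}. The positive system of Step 2 comes from \cite{S1}, \cite{S2}. Step 3 is an infinitesimal variant of the cross--section arguments of \cite{S1} and \cite{HL}.

\end{document}
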